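\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\ed}{\mathtt{ed}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\CC}{\mathcal C}
\newcommand{\SC}{\mathcal S}
\newcommand{\WC}{\mathcal W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\thr}{thr}
\DeclareMathOperator{\loss}{loss}

\title{Edit Distance in Sublinear Time:\\ a Constant Factor on Far Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We approximate the edit distance of two length-$n$ strings, up to an absolute constant factor and an additive $o(n)$ term, in randomized time $n^{1-\Omega(1/\log\log n)}$. In particular, there is a constant $C$ such that, for every fixed $\eps>0$, distance at most $\eps n$ can be distinguished from distance above $C\eps n$ without reading most of the input. Constant factors were known in time $n^{1+\eps}$~\cite{AN20} and, recently, $n^{1+o(1)}$~\cite{Ope26}. Sublinear-time algorithms for such distances needed a gap that grows with $n$.

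The algorithm gains time by comparing many short substrings at once, through matrix multiplication and the triangle inequality. This gain is smaller than the overhead of the sampling that extends it to long strings. We therefore cross most scales by a different procedure, whose overhead is polylogarithmic, and pay for sampling on only a small fraction of them.
\end{abstract}

\section{Introduction}

The edit distance $\ed(x,y)$ is the least number of single-character insertions, deletions and substitutions that turn $x$ into $y$. Dynamic programming finds it in quadratic time, and the Strong Exponential Time Hypothesis rules out a polynomial improvement~\cite{BI15}. Much of the work on the problem therefore concerns approximation.

A constant factor in truly subquadratic time was first obtained in~\cite{CDG18}. The time was reduced to $n^{1+\eps}$ for far pairs of strings in~\cite{KS20b,BR20}, and for all pairs by Andoni and Nosatzki~\cite{AN20}, with a factor depending on $\eps$. This year, following~\cite{MR26}, a $(1+\eps)$-approximation in time $n^{1+o(1)}$ was given in~\cite{Ope26}. All of these bounds are superlinear.

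A second line of work asks what can be learned in less than linear time. Here one wants to distinguish $\ed(x,y)\le k$ from $\ed(x,y)>K$. Batu et al.~\cite{BEK03} did this for $k=n^\alpha$ and $K=\Omega(n)$ in time $\tO(n^{\max\{\alpha/2,\,2\alpha-1\}})$. Later work brought the gap $K/k$ down to subpolynomial in a wide range of parameters, and~\cite{BCFK24} asks whether a constant gap is possible. Consider the basic testing question in which $k=\eps n$ and $K=C\eps n$. To our knowledge it had no sublinear algorithm, nor even one running in time $\tO(n)$.

\paragraph{Our main result} is a sublinear algorithm for this question.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a randomized algorithm with the following guarantee. Given random access to $x,y\in\Sigma^n$, it runs in time $n^{1-\Omega(1/\log\log n)}$ and, with high probability, outputs $\Delta$ such that
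\[
\ed(x,y)\le\Delta\le C\cdot\Big(\ed(x,y)+n/2^{(\log\log n)^{1/3}}\Big).
\]
\end{theorem}

Thus the gap problem with $K=2Ck$ is solved in sublinear time for every $k\ge n/2^{(\log\log n)^{1/3}}$.

The theorem has two limitations. Like the results of~\cite{KS20b,BR20}, it gives a multiplicative approximation only for far pairs, and our additive term is larger than theirs. We do not obtain a constant factor in linear time for all distances. Also, the saving $n^{\Omega(1/\log\log n)}$ exceeds every polylogarithm but is not polynomial, so the question of~\cite{BCFK24} remains open for truly sublinear time. We make no attempt to optimize $C$.

Section~\ref{sec:setup} fixes notation and Section~\ref{sec:overview} explains the ideas. Section~\ref{sec:top} derives Theorem~\ref{thm:main} from three components, which are proved in the remaining sections.

\subsection{Related work}

Sublinear algorithms for gap edit distance include~\cite{AO12,GKS19,KS20a,GKKS22,BCFN22,BCFK24}. Andoni, Krauthgamer and Onak~\cite{AKO10} obtained a polylogarithmic factor while sampling only one of the two strings. They also showed that $n^{\Omega(1/\log\log n)}$ samples are necessary, even if the other string is known.

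Our sampling procedure (Section~\ref{sec:rows}) is an additive version of the scheme of~\cite{Ope26}. From that paper we take the refinement in rounds, the narrow bands, and the use of entropy-regularized prediction~\cite{RS13}. The observation that an alignment is nearly straight at most scales is from~\cite{MR26}. We give a full proof because we need arbitrary costs, samples that do not depend on the input, and an explicit overhead. The unbalanced prior used there is a device from~\cite{EKMW08}.

Routing distances through random centers and searching separately for the remaining matches goes back to~\cite{CDG18}. Sampling both strings so that the samples meet is from~\cite{BEK03}. Matrix multiplication was used to find close pairs in~\cite{Val15,AW15}, and the alternative between a dense cluster and a good filter appears in~\cite{Ind01}. The game in Section~\ref{sec:short} is a Karchmer--Wigderson game~\cite{KW90}, used linearly as in a monotone span program~\cite{KW93}.

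\section{Preliminaries: Setup and Notations}\label{sec:setup}

We work on a word RAM, and symbols have $O(\log n)$ bits. Appending a common suffix does not change the distance, so we assume that $n$ is a sufficiently large power of two. All other lengths are powers of two as well, and are at most $n$. The notation $\tO$ hides powers of $\log n$. \emph{With high probability} (whp) means with probability $1-n^{-c}$ for any desired constant $c$. Our procedures take polynomial time on every execution, so such failures do not affect expected running times.

Throughout, $\log$ is binary and
\[
L=\log n,\quad \ell=\log L,\quad \eps=2^{-\lceil\ell^{1/3}\rceil},\quad
M=2^{\lfloor\ell/10\rfloor},\quad \delta=2^{-\lceil2\ell\rceil},\quad
\gamma=\ell^{-0.6},\quad G=n^{3\gamma}.
\]
So $1/\eps$ exceeds every power of $\ell$ and is $L^{o(1)}$, while $M\approx L^{0.1}$ and $\delta\approx L^{-2}$. The important relation is $\gamma^2\ll1/\ell\ll\gamma$.

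\subsection{Alignments}

We write $v(a,b]=v_{a+1}\cdots v_b$, where positions past the end of $v$ hold a dummy symbol. The \emph{window} of length $w$ at $a$ is $v(a,a+w]$. Edit distance is a metric and is subadditive under concatenation. Moving an endpoint of a substring by one changes it by at most one.

\begin{definition}
A \emph{regular alignment} of length $w$ and cost $r$ is a nondecreasing map $\pi:\{0,\dots,w\}\to\{0,\dots,w\}$ together with a set of at most $r$ \emph{bad} rows in $\{1,\dots,w\}$. The other rows are \emph{good}. We require $\pi(0)=0$, $\pi(w)\ge w-r$, and $\pi(t)-\pi(t-1)\le2$ for all $t$, with $\pi(t)-\pi(t-1)=1$ on good rows. It \emph{aligns} $u$ to $v$ if $u_t=v_{\pi(t)}$ on every good row.
\end{definition}

\begin{lemma}\label{lem:regular}
Any two strings $u,v$ of length $w$ are aligned by a regular alignment of cost $\ed(u,v)$.
\end{lemma}
\begin{proof}
Fix an optimal edit sequence, read from left to right. Let $i_t$ count the insertions immediately before $u_t$. Let $f(t)$ count the letters of $v$ produced once $u_t$ has been processed, with $f(0)=0$. Put $\pi(0)=0$, $\pi(t)=\min\{f(t),\pi(t-1)+2\}$ and $b=f-\pi$.

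Call row $t$ late if $b(t-1)+i_t\ge1$. On a late row $b(t)\le b(t-1)+i_t-1$, and on any other row $b(t)=b(t-1)=0$. Summing, the number of late rows plus $w-\pi(w)$ is at most the number of insertions. Declare bad the rows that are late, deleted or substituted.
\end{proof}

\subsection{Intervals and states}

Let $u,v$ have length $W=w_0M^J$, where $w_0\ge1/\delta$, and put $w_j=w_0M^j$. Split $(0,W]$ into a complete $M$-ary tree whose \emph{nodes} at level $j$ are intervals $I$ of length $w_j$. The leaves are at level $0$. A \emph{cut} is a set of nodes that partitions $(0,W]$.

A \emph{state} at level $j$ is a pair $q=(a,b)$ of multiples of $\delta w_j$ with $0\le a\le b\le W$ and $b-a\le2w_j$. For a node and states of that level, define
\[
e(I,q)=\ed(u_I,v(a,b])/w_j\in[0,2],\qquad \dist(q,q')=(|a-a'|+|b-b'|)/w_j .
\]
The function $e(I,\cdot)$ is $1$-Lipschitz.

Let $\pi$ be the alignment of Lemma~\ref{lem:regular}, and let $\beta(I)$ count its bad rows in $I$. For $I=(s,t]$, the \emph{true state} $q_I=(a,b)$ is obtained by rounding $\pi(s)$ and $\pi(t)$ down to multiples of $\delta|I|$. The \emph{true window} of $I$ is $v(a,a+|I|]$. A bad row costs at most two edits and changes the length by at most one, so
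\begin{equation}\label{eq:true}
\ed\big(u_I,v(a,a+|I|]\big)\le3\beta(I)+2\delta|I|,\qquad \big|b-a-|I|\big|\le\beta(I)+\delta|I|.
\end{equation}

\subsection{Estimators}

An \emph{estimate} for two strings $u,v$ of length $w$ is a number between $\ed(u,v)$ and $O(\ed(u,v)+\eps w)$. The hidden constant is absolute. It grows when procedures are composed, but our compositions have constant depth.

\begin{definition}
Let $\tau,p_A,p_B\ge1$. A \emph{$(\tau,p_A,p_B)$-estimator} for length $w$ receives two polynomially long lists $A,B$ of pointers to strings of length $w$. Whp it returns estimates for all pairs in $A\times B$. Its expected time is $|A||B|\tau+|A|p_A+|B|p_B$.
\end{definition}

By symmetry, $p_A$ and $p_B$ can be exchanged. The only algorithmic result that we use beyond textbook ones is the following.

\begin{fact}[\cite{Cop82}; see also~\cite{Wil14}]\label{fact:mm}
An $N\times N^{0.1}$ matrix and an $N^{0.1}\times N$ matrix, with integer entries of $\log^{O(1)}N$ bits, can be multiplied in time $N^2\log^{O(1)}N$.
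\end{fact}

\section{Technical Overview}\label{sec:overview}

\subsection{Prior work and main obstacles}

Cut $x$ into blocks. An alignment is a path through a grid whose rows are these blocks and whose cells are distances to windows of $y$. The ideas of~\cite{Ope26} allow us to read only about $m^{\gamma}$ out of $m$ rows. However, each row that is read is compared with all of $y$, which already takes linear time. Moreover, by~\cite{AKO10}, the number of rows cannot drop below $n^{\Omega(1/\log\log n)}$ when this is done across all scales.

We therefore need to evaluate cells in less time than their length. We can do so for large batches of strings of length $d=n^{\Theta(1/\ell)}$, saving a factor of almost $d$. But our sampling overhead is $n^\gamma$, which is much larger than $d$.

\subsection{Our high-level approach}

We use row sampling with expensive cells only over ranges of scales of ratio $n^{O(\gamma)}$. There its overhead is $n^{O(\gamma^2)}=d^{o(1)}$. The remaining scales are crossed as follows.

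At every scale, choose random windows as \emph{landmarks}. If a block is about as close to a landmark as to its true partner, then the triangle inequality estimates the relevant cell by a table lookup. Lookups for long blocks are so cheap that we can afford the full overhead $n^\gamma$ on them.

Otherwise the block is \emph{isolated}: very few windows are as close to it as its partner. Suppose that many leaves are isolated together with all their ancestors. Then a single random branch finds the alignment. We list the few matches of its leaf, extend them to the parent, verify them, and continue upward. The candidates are so rare that verification can again afford the overhead $n^\gamma$. Only the listing at the leaf is expensive, and it is done polylogarithmically many times.

\subsection{Batches of short strings}

Landmarks also handle the dense part of a batch of short strings. For the sparse part we construct a low-rank matrix that is large on every near pair and small on average. Matrix multiplication then identifies the few pairs worth checking.

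The matrix is built by a perceptron. The perceptron could get stuck only at a signed object that looks like a distribution over near pairs and their alignments. Two such alignments from a common string would show that many pairs are close, contradicting sparsity. To make this argument work for signed objects, we express it through a communication game with $O(\ell\log d)$ bits. This is what limits $d$ to $n^{O(1/\ell)}$.

\section{Top Level Algorithm}\label{sec:top}

\subsection{Main guarantees}

\begin{theorem}[row sampling; see Section~\ref{sec:rows}]\label{thm:rows}
Let $u,v$ have length $W=w_0m$, where $w_0\ge1/\delta$ and $m=M^J\ge n^{1/\ell^2}$. Fix a table $c$ with $e(I,q)\le c(I,q)\le2$ for all nodes and states, and fix a cut $\CC$. Given access to $c$, but not to $\CC$, the algorithm \textsc{RowSample} outputs $\Delta$ such that whp
\[
\ed(u,v)\le\Delta\le\sum_{I\in\CC}|I|\,c(I,q_I)+O(\ed(u,v)+\eps W).
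\]
It takes time $m^{1+\gamma}$. It reads $c$ at no more than $m^\gamma$ nodes, which are determined by its coins alone.
\end{theorem}

\begin{corollary}[lifting]\label{cor:lift}
Let $w\ge1/\delta$, and let $m\ge n^{1/\ell^2}$ be a power of $M$. A $(\tau,p_A,p_B)$-estimator for length $w$ yields an $(m^{1+2\gamma}\tau,\ m^\gamma p_A,\ m^{1+2\gamma}p_B)$-estimator for length $wm$.
\end{corollary}
\begin{proof}
Let $B'$ list the $|B|(m/\delta+1)$ windows of length $w$ that start at multiples of $\delta w$ in the strings of $B$. For each leaf $I$, imagine a separate call of the given estimator on $\{u_I:u\in A\}$ and $B'$. For a pair $(u,v)$, let $w\cdot c(I,(a,b))$ be the estimate for $u_I$ and the window at $a$, plus $|b-a-w|$, capped at $2w$. Put $c=2$ at internal nodes.

Run \textsc{RowSample} on every pair, using the same coins. The tables are independent of these coins, and only $m^\gamma$ of the calls have to be made. Take $\CC$ to be the set of leaves. By~\eqref{eq:true}, $|I|c(I,q_I)=O(\beta(I)+\eps|I|)$, so the outputs are estimates. The time bound follows because $m^\gamma$ exceeds every power of $L$.
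\end{proof}

Apply the corollary to the quadratic dynamic program at a length in $[1/\delta,M/\delta)$. This gives the \emph{basic estimator}, which handles a single pair of any length $w\ge G$ in time $wG$.

\begin{theorem}[short strings; see Section~\ref{sec:short}]\label{thm:short}
There is a constant $c_0>0$ such that every length $d\in(n^{c_0/\ell}/M,\ n^{c_0/\ell}]$ has an $(\tO(1),n^{0.01},n^{0.01})$-estimator.
\end{theorem}

From now on, $d$ is the length in this range for which $n/d$ is a power of $M$. Note that
\begin{equation}\label{eq:scales}
n^{O(\gamma^2)}=d^{o(1)}\qquad\text{and}\qquad d=G^{o(1)}.
\end{equation}

\begin{theorem}[long strings; see Section~\ref{sec:long}]\label{thm:long}
Every length $W\ge n^{0.9}$ for which $W/d$ is a power of $M$ has a $(W/d^{0.8},\ WG^4,\ WG^4)$-estimator.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $m\in[G^5,MG^5)$ be a power of $M$, and let $W=n/m^2$. Start from Theorem~\ref{thm:long}, with $\tau=W/d^{0.8}$ and $p=WG^4$. Lift by the factor $m$, exchange the two lists, and lift by $m$ again. The result is an estimator for length $n$ with parameters
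\[
\big(m^{2+4\gamma}\tau,\ m^{1+3\gamma}p,\ m^{1+3\gamma}p\big).
\]
By~\eqref{eq:scales}, its expected time on the single pair $(x,y)$ is at most
\[
n\,m^{4\gamma}/d^{0.8}+2n\,m^{3\gamma}G^4/m\le n/d^{0.7}=n^{1-\Omega(1/\ell)}.
\]
Run $O(L)$ independent copies, stop each at twice this bound, and return the answer of any copy that finishes. Whp there is one, and its answer is an estimate.\qed

\section{Long Strings Algorithm: Proof of Theorem~\ref{thm:long}}\label{sec:long}

Let $m_0\in[G^2,MG^2)$ be a power of $M$, and put $w_0=dm_0$. Lifting Theorem~\ref{thm:short} by $m_0$ and using~\eqref{eq:scales} gives a $(w_0/d^{0.9},n^{0.02},n^{0.02})$-estimator for length $w_0$. We call it the \emph{leaf estimator}. Let $C_1$ be a constant such that both the leaf estimator and the basic estimator return at most $C_1(\ed+\eps w)$ on length $w$. We use the tree with leaf length $w_0$ and root length $W=w_J$.

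\subsection{The algorithm}

\paragraph{Landmarks.} Let $\WC_j$ list all windows of length $w_j$ that start at a multiple of $\delta w_j$ in a string of $B$. Thus $|\WC_j|\le2|B|W/(\delta w_j)$. Draw $G^2$ landmarks uniformly from $\WC_j$. Using the basic estimator, compare each landmark with all of $\WC_j$, and with $u_I$ for every $u\in A$ and every node $I$ at level $j$.

Fix $u\in A$. Let $\rho(I)$ be the smallest estimate between $u_I$ and a landmark, attained by the landmark $z_I$. Put
\[
\thr(I)=\rho(I)/C_1-\eps|I|.
\]
For each $v\in B$ we compute up to two numbers and return the smaller.

\paragraph{Routing.} Let $|I|\cdot c(I,(a,b))$ be the sum of $\rho(I)$, the estimate between $z_I$ and the window of $v$ at $a$, and $|b-a-|I||$, capped at $2|I|$. By the triangle inequality $c\ge e$. The first number is the output of \textsc{RowSample} on this table.

\paragraph{Search.} Put $D=2^{\lfloor L/10\rfloor}$ and split $[0,W]$ into $D$ equal \emph{zones}. Repeat the following $L^2$ times.
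\begin{enumerate}
\item Draw $D$ independent uniform leaves and one uniform zone. The \emph{candidates} at level $0$ pair a drawn leaf with a level-$0$ window of $v$ that starts in the zone. Estimate all their distances by one call of the leaf estimator.
\item A candidate with node $I$ \emph{survives} if its estimate is below $\thr(I)$. A survivor at level $j<J$ creates candidates at level $j+1$. They pair the parent of $I$ with each level-$(j+1)$ window of $v$ whose start is within $3w_{j+1}$ of the start of the surviving window. Remove duplicates, and estimate the distances by the basic estimator.
\item If a candidate survives at level $J$, run the basic estimator on $(u,v)$. This gives the second number.
\end{enumerate}

\subsection{Correctness analysis}

Assume that all estimates are correct, and let $k=\ed(u,v)$. Both numbers are at least $k$, and the second is an estimate whenever it is computed.

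Let $e_I$ be the distance from $u_I$ to its true window. Call $I$ \emph{isolated} if $C_1(e_I+\eps|I|)<\thr(I)$. If $I$ is not isolated, then $\rho(I)=O(e_I+\eps|I|)$. The triangle inequality and~\eqref{eq:true} then give
\[
|I|\,c(I,q_I)=O(\beta(I)+\eps|I|).
\]
Let $X$ be the set of leaves that are isolated together with all their ancestors. The maximal non-isolated nodes and the leaves in $X$ form a cut. By Theorem~\ref{thm:rows}, the first number is $O(k+\eps W+|X|w_0)$. So we are done unless $|X|w_0>2k+\eps W$.

In that case, remove from $X$ the leaves with $\beta(I)\ge w_0/2$. There are at most $2k/w_0$ of them, so at least an $\eps$ fraction of all leaves remains. Across each remaining leaf, $\pi$ advances by at least $w_0/2$. For a zone $Z$, let $f_Z$ be the fraction of all leaves that remain in $X$ and have a true window starting in $Z$. Then $f_Z\le3/D$ and $\sum_Zf_Z\ge\eps$. One repetition makes such a leaf and its true window a candidate with probability
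\[
\E_Z\big[1-(1-f_Z)^D\big]=\Omega(\E_Z[Df_Z])=\Omega(\eps).
\]
Whp this happens in some repetition. An isolated node survives with its true window. The true window of its parent starts within $3w_{j+1}$, and so becomes a candidate. By induction the root survives, and the second number is computed.

\subsection{Runtime complexity}

The landmark comparisons take time $\tO((|A|+|B|)WG^3)$. Routing takes time $(W/w_0)^{1+\gamma}\le W/d$ per pair. In Step~1 the two lists have sizes $D$ and $\tO(W/(Dw_0))$, so the call takes time $\tO(W/d^{0.9})$.

It remains to count survivors. Fix $u$, and call a node $I$ and a window in $\WC_j$ a \emph{rare pair} if their true distance is below $\thr(I)$. Every survivor is a rare pair. No landmark forms a rare pair with $I$. Whp the landmarks include one of the closest $O(L/G^2)$ fraction of windows, for every $u$ and $I$. Hence there are $O((W/w_j)|\WC_j|L/G^2)$ rare pairs at level $j$.

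A given pair becomes a candidate only if $I$ contains a drawn leaf and the window starts within $4w_j$ of the drawn zone. In one repetition this has probability
\[
\min\{1,Dw_j/W\}\cdot O(1/D+w_j/W)=O(w_j/W).
\]
So the expected number of survivors at level $j$, over all $v\in B$, is $\tO(|\WC_j|/G^2)$. Each causes $\tO(w_jG)$ work. The total is $\tO(|B|W/G)$ for each $u$. By~\eqref{eq:scales}, all the per-pair costs together are at most $W/d^{0.8}$.\qed

\section{Short Strings Algorithm: Proof of Theorem~\ref{thm:short}}\label{sec:short}

Let $N=\lceil n^{0.004}\rceil$. We show how to estimate all distances within a list of $N$ strings of length $d$ in time $\tO(N^2)$. The theorem follows by splitting $A$ and $B$ into groups of size at most $N/2$, and processing each pair of groups, padded with repetitions.

Below, $K=d^{O(\ell)}$ is a bound on the size of a certain tree, and $K\ge d$. We choose $c_0$ so small that every quantity of the form $K^{O(1)}$ is at most $N^{0.01}$.

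\begin{lemma}[filter]\label{lem:filter}
Let $r\in[\eps d,d]$. Let $\SC$ be a list of between $N/d^2$ and $N$ strings of length $d$. Suppose that at most a $K^{-12}/4$ fraction of its ordered pairs are within distance $7r$. In time $\tO(N^2)$ we can list at most $N^2/d^3$ pairs, among them all pairs within distance $r$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:short} using Lemma~\ref{lem:filter}]
Draw $K^{15}$ landmarks from the list and compute their exact distances to all $N$ strings. Let $\rho(z)$ be the distance from $z$ to its nearest landmark. Whp, for every $z$, only $O(NL/K^{15})$ strings are at distance less than $\rho(z)$ from $z$.

For $r=\eps d,2\eps d,\dots,d$, let $\SC_r=\{z:\rho(z)>7r\}$. If $|\SC_r|<N/d^2$, compute all distances in $\SC_r$ exactly. Otherwise the fraction of its pairs within distance $7r$ is $O(Ld^2/K^{15})\le K^{-12}/4$. Apply Lemma~\ref{lem:filter}, and compute the distances of the listed pairs exactly. Each exact computation takes time $O(d^2)$.

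For every other pair, return the shorter of the two routes through the nearest landmark of one of its strings. Consider a pair at distance $k$, and let $r$ be the least radius with $r\ge k$. If both strings are in $\SC_r$, the answer is exact. Otherwise it is at most $k+14r=O(k+\eps d)$.
\end{proof}

\subsection{A game for far pairs}

Call a pair \emph{near} if its distance is at most $r$, and \emph{far} if its distance exceeds $7r$. A referee holds a far pair $u,u'$. Two players hold arbitrary regular alignments $\pi,\pi'$ of length $d$ and cost $r$. Let $\beta(t)$ and $\beta'(t)$ count their bad rows up to $t$.

The game has $\log d$ rounds and maintains an interval $(s,t]$, initially $(0,d]$. In a round, the first player announces $\pi$ and $\beta$ at $s$, at $t$ and at the midpoint. The six numbers are rounded down to multiples of $\max\{1,\delta(t-s)\}$. The second player does the same. The referee then selects one half of the interval.

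\begin{lemma}\label{lem:game}
The referee has a strategy such that the final row $t$ is good for both players and $u_{\pi(t)}\ne u'_{\pi'(t)}$.
\end{lemma}
\begin{proof}
Put $\Psi(t)=\ed\big(u(0,\pi(t)],\,u'(0,\pi'(t)]\big)-2\beta(t)-2\beta'(t)$. Then $\Psi(0)=0$ and $\Psi(d)>7r-2r-4r\ge\eps d$.

The messages determine $\Psi$ at the three points to within $6\delta(t-s)$. The referee selects the half with the larger estimated increase. The slope $(\Psi(t)-\Psi(s))/(t-s)$ then falls by at most $24\delta$ per round. Since $24\delta L<\eps$, the final row satisfies $\Psi(t)>\Psi(t-1)$.

In one row the edit distance grows by at most $2$. So the row is good for both players, and the two new letters differ.
\end{proof}

A \emph{view} is a sequence of one player's messages and the referee's choices, stopped at any point, that is consistent with some regular alignment of cost $r$. Views form a tree, whose root is the empty view $\emptyset$. Given the previous round, each announced number has $O(1/\delta)$ possible values. So there are at most $K=d^{O(\ell)}$ views. They can be listed in time $K^{O(1)}$, because consistency is decided by dynamic programming over the triples $(t,\pi(t),\beta(t))$.

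The last message is exact. Thus a complete view $h$ determines its final row $t(h)$, whether that row is good, and the position $p(h)=\pi(t(h))$. We call $h$ good if the row is good.

A \emph{flow} is a real vector $\phi$ indexed by views that satisfies two linear conditions. If the player moves at $h$, then $\phi_h$ is the sum of $\phi$ over the children of $h$. If the referee moves at $h$, then $\phi_h$ equals the value at each of the two children. The views consistent with one alignment form a $0/1$ flow with $\phi_\emptyset=1$. For each near pair $(z,u)$, fix such a flow $\omega(z,u)$ from an alignment of $z$ to $u$. Then
\begin{equation}\label{eq:match}
\omega(z,u)_h=1\text{ for a good complete view }h\quad\Longrightarrow\quad z_{t(h)}=u_{p(h)}.
\end{equation}

For a far pair $(u,u')$, let $\mathcal L(u,u')$ consist of the pairs of complete views that can occur together under the referee's strategy. By induction on the rounds, any two flows satisfy
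\begin{equation}\label{eq:product}
\phi_\emptyset\,\phi'_\emptyset=\sum_{(h,h')\in\mathcal L(u,u')}\phi_h\,\phi'_{h'}.
\end{equation}
By Lemma~\ref{lem:game}, in each term both views are good, $t(h)=t(h')$, and $u_{p(h)}\ne u'_{p(h')}$. Identity~\eqref{eq:product} does not require the flows to be nonnegative.

\subsection{Constructing the filter: proof of Lemma~\ref{lem:filter}}

An \emph{array} $P$ assigns to each $(z,u)\in\SC^2$ a vector $P(z,u)$ indexed by views. Its coordinates $P_h$ are matrices. All inner products, matrix products and norms are taken with respect to the uniform probability measure on $\SC$. For example, $\|P\|^2=\E_{z,u}\|P(z,u)\|_2^2$. Let $\Pi$ be the orthogonal projection onto flows, applied entry by entry, and let $\mathbf 1_h$ be the unit vector of view $h$.

Let $b=O(L)$ be the number of bits in a symbol. For a position $p$ and $i\le b$, let $\chi_{p,i}(z)=\pm1$ be given by the $i$th bit of $z_p$. For a good complete view $h$ and functions $f,g$ on $\SC$ of norm at most one, define
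\[
R(z,u)=\big(\chi_{t(h),i}(z)-\chi_{p(h),i}(u)\big)f(z)g(u)\,\mathbf 1_h .
\]
By~\eqref{eq:match}, $R(z,u)$ is orthogonal to $\omega(z,u)$ for every near pair.

Put $\xi=K^{-3}$ and $\Lambda=4K^2b/\xi$. A \emph{step} is either the constant array $Y_0=\Pi\mathbf 1_\emptyset$ or an array $Y_0-\Lambda\Pi R$. Every step $Y$ has flows as entries, satisfies $\|Y\|\le3\Lambda$, and has
\begin{equation}\label{eq:one}
\ip{Y(z,u)}{\omega(z,u)}=1\quad\text{for every near pair }(z,u).
\end{equation}

\begin{lemma}\label{lem:step}
For every array $P$ whose entries are flows, some step $Y$ satisfies $\ip PY\le\xi\|P\|$.
\end{lemma}
\begin{proof}
Let $\mu=\ip P{Y_0}=\E P_\emptyset$. If $\mu\le\xi\|P\|$, take $Y_0$. Otherwise define
\[
Q_{h,h'}(u,u')=\E_z P_h(z,u)P_{h'}(z,u'),\qquad Q=Q_{\emptyset,\emptyset}.
\]
We have $\E Q=\E_z(\E_uP_\emptyset)^2\ge\mu^2$ and $\|Q\|\le\|P\|^2$. The pairs that are not far have measure at most $\xi^4/4$. By Cauchy--Schwarz they contribute at most $\xi^2\|P\|^2/2\le\mu^2/2$ to $\E Q$. The far pairs therefore contribute at least $\mu^2/2$.

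For a far pair, apply~\eqref{eq:product} to $P(z,u)$ and $P(z,u')$ and average over $z$. In each term the two letters differ in some bit, so
\[
|Q(u,u')|\le\frac12\sum_{h,h',i}\big|\big(\chi_{p(h),i}(u)-\chi_{p(h'),i}(u')\big)Q_{h,h'}(u,u')\big|.
\]
Here $h,h'$ range over all good complete views with $t(h)=t(h')$.

Let $V_{h,i}(z,u)=(\chi_{t(h),i}(z)-\chi_{p(h),i}(u))P_h(z,u)$, and let $\sigma$ be the largest operator norm of these matrices. Since $t(h)=t(h')$, the expression inside the absolute value is the $(u,u')$ entry of
\[
P_h^{\top}V_{h',i}-V_{h,i}^{\top}P_{h'}.
\]
This matrix has norm at most $2\sigma\|P\|$. Hence $\mu^2/2\le K^2b\,\sigma\|P\|$, which gives $\sigma\ge2\mu/\Lambda$.

Choose $h,i,f,g$ with $\E[f(z)V_{h,i}(z,u)g(u)]\ge\sigma/2$. Then $\ip P{\Pi R}=\ip PR\ge\mu/\Lambda$, and the corresponding step has $\ip PY\le0$.
\end{proof}

Start from $P=0$, and add a step given by Lemma~\ref{lem:step} a total of $T=9\Lambda^2/\xi^2$ times. Each addition raises $\|P\|^2$ by at most $2\xi\|P\|+9\Lambda^2$. By induction, $\|P\|\le\xi t+3\Lambda\sqrt t$ after $t$ steps. The average $\bar P=P/T$ therefore has $\|\bar P\|\le2\xi$.

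By~\eqref{eq:one} and $\|\omega(z,u)\|_2^2\le K$, every near pair has $\|\bar P(z,u)\|_2^2\ge1/K$. By Markov's inequality, the fraction of pairs on which this quantity is at least $1/(2K)$ is at most $8K\xi^2\le d^{-3}$. So it suffices to compute it for all pairs to within $1/(4K)$, and to list those whose computed value is at least $3/(4K)$.

We store $P$ as a sum of $O(T)$ terms $f(z)g(u)\phi$, with $\phi$ a fixed rational vector. Each matrix $V_{h,i}$ is then given in factored form, with rank $O(T)$. Standard linear algebra finds $f,g$ within the factor two allowed above, in time $NK^{O(1)}$ and with entries of $O(L)$ bits. Rounding $f$ and $g$ does not affect~\eqref{eq:one}. Finally, the matrix of the values $\|\bar P(z,u)\|_2^2$ has an explicit factorization of rank $O(T^2)\le N^{0.1}$, with polynomially bounded entries. Round the factors to $O(L)$ bits and apply Fact~\ref{fact:mm}.\qed

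\section{Row Sampling Algorithm: Proof of Theorem~\ref{thm:rows}}\label{sec:rows}

The algorithm improves a table of upper bounds in $S$ rounds, where $S$ is much smaller than the depth $J$. A node knows the earlier tables of all its children, but it only samples their current ones. We use
\[
S=\lceil J/\ell\rceil,\qquad\theta=\eps^4,\qquad\zeta=L^{-4}.
\]
The hypothesis on $m$ gives $L/\ell^3\le J\le L$.

\subsection{A monotone prediction rule}

Let $\mathcal P$ be a polytope whose points are tuples $p=(p_i)$ of probability vectors. Fix priors $\nu_i$ of full support and a rate $\eta>0$. Write
\[
\ip pz=\avg_i\sum_qp_i(q)z_i(q),\qquad H(p)=\avg_i\KL(p_i\|\nu_i),\qquad
\Phi(Z)=\min_{p\in\mathcal P}\big\{\ip pZ+H(p)/\eta\big\}.
\]
Consider loss vectors $2\equiv z^0\ge z^1\ge\dots\ge z^S\ge-1$, and let $Z^t=z^1+\dots+z^t$. Let $p^t$ attain $\Phi(Z^{t-1}+z^{t-1})$. The \emph{rule} outputs $h_0=2$ and
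\[
h_t=\lambda_t-\ip{p^t}{z^{t-1}-z^t},\qquad\text{where}\quad\lambda_t=\Phi(Z^{t-1}+z^{t-1})-\Phi(Z^{t-1}).
\]
Both $\lambda_t$ and $p^t$ depend only on rounds before $t$.

\begin{lemma}\label{lem:rule}
\begin{enumerate}
\item[(a)] $\min_{p\in\mathcal P}\ip p{z^t}\le h_t\le\lambda_t\le h_{t-1}$.
\item[(b)] Suppose that for all $t$ and $i$ the entries of $z_i^{t-1}-z_i^t$ differ by at most $\rho\le1/\eta$. Then every $p\in\mathcal P$ satisfies
\[
\sum_{t=1}^Sh_t\le\sum_{t=1}^S\ip p{z^t}+H(p)/\eta+3\eta\rho .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f_t=\Phi(Z^t)-\Phi(Z^{t-1})$. Using $p^t$ in the minimum for $\Phi(Z^t)$ gives $f_t\le h_t$. Using the minimizer for $Z^t$ in $\Phi(Z^{t-1})$ gives $f_t\ge\min_p\ip p{z^t}$. Concavity of $\Phi$ gives $\lambda_{t+1}\le f_t$, and $\lambda_1=2$. This proves (a).

For (b), put $\hat Z=Z^{t-1}+z^{t-1}$ and $D=z^{t-1}-z^t\ge0$. Optimality of $p^t$ implies that, for every $p\in\mathcal P$,
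\[
\ip p{\hat Z}+H(p)/\eta\ge\Phi(\hat Z)+\avg_i\KL(p_i\|p_i^t)/\eta.
\]
Subtract $\ip pD$, and minimize the right side over all tuples of probability vectors. This yields
\[
\Phi(Z^t)\ge\Phi(\hat Z)-\tfrac1\eta\avg_i\ln\E_{p_i^t}e^{\eta D_i}\ge\Phi(\hat Z)-(1+\eta\rho)\ip{p^t}D .
\]
For the last step, subtract the least entry from each $D_i$ and use $e^a\le1+a+a^2$ on $[0,1]$. Thus $h_t-f_t\le\eta\rho\ip{p^t}D\le\eta\rho(h_{t-1}-h_t)$. Sum over $t$, using $h_0-h_S\le3$ and $\Phi(0)\ge0$.
\end{proof}

\subsection{The algorithm}

We define tables $T_t(I,q)$ for $0\le t\le S$, with $T_0\equiv2$. At a leaf, for $t\ge1$,
\[
T_t(I,q)=\min_{q'}\{c(I,q')+\dist(q,q')\}.
\]
For each level $j\ge1$, draw once a uniform \emph{margin} $\alpha_j\in[\theta,2\theta]$.

\paragraph{Actions.} Let $I$ be a node at level $j\ge1$ with children $I_1,\dots,I_M$, and let $q=(a,b)$. An \emph{action} is a sequence $a_0\le\dots\le a_M$ such that each $(a_{i-1},a_i)$ is a state at level $j-1$, and $|a_0-a|,|a_M-b|\le\delta w_j$. Its \emph{value} in round $t$ is $\avg_iT_t(I_i,(a_{i-1},a_i))$. It is \emph{narrow} if
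\[
|a_i-a-i(b-a)/M|\le\theta w_{j-1}\quad\text{for all }i.
\]
The straight sequence $a_i=a+i(b-a)/M$ is always a narrow action.

The children's tables define three sequences for $(I,q)$, each equal to $2$ at $t=0$.
\begin{itemize}
\item $N_t$ is the output of the rule on the convex hull of the narrow actions. The losses are the children's tables, and $\eta=\theta^{-1/2}$. The prior $\nu_i$ is uniform on the states of $I_i$ that occur in narrow actions.
\item $F_t$ is the minimum of $c(I,q)$ and the values of all actions in round $t-1$.
\item $U_t$ is the output of the rule on a single simplex with the two losses $N_t,F_t$. The prior is $(1-\theta^2,\theta^2)$, and $\eta=\theta$.
\end{itemize}
Let $E_t(q)=\min_{q'}\{U_t(q')+\dist(q,q')\}$, which is $1$-Lipschitz.

The tables will be nonincreasing in $t$. By Lemma~\ref{lem:rule}(a), so are $N_t$, $F_t$, $U_t$ and $E_t$. Expanding the two rules gives
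\begin{equation}\label{eq:affine}
U_t(q)=\Lambda_t(q)-\avg_i\sum_{q'}\mu_{i,q}(q')\big(T_{t-1}(I_i,q')-T_t(I_i,q')\big),\qquad\Lambda_t\le U_{t-1}.
\end{equation}
Each $\mu_{i,q}$ is nonnegative and has sum at most one. Both $\Lambda_t$ and the $\mu_{i,q}$ depend only on rounds before $t$.

\paragraph{Runs.} The procedure $\textsc{Run}(I,t)$ returns a random vector $X$ indexed by states. At a leaf it returns $T_t$. At level $j\ge1$ it does the following, where $T_{t-1}$ denotes $T_{t-1}(I,\cdot)$.
\begin{enumerate}
\item Compute $\Lambda_t$ and $\mu$ from the earlier tables of all children.
\item Draw $\theta^{-5}+1$ independent \emph{samples}. For each, choose $i$ uniformly, call $X'=\textsc{Run}(I_i,t)$, and form the vector
\[
Y(q)=\sum_{q'}\mu_{i,q}(q')\big(T_{t-1}(I_i,q')-X'(q')\big).
\]
\item Split the first $\theta^{-5}$ samples into $\theta^{-1/2}$ equal groups. Let $\tilde U(q)$ be the median of the group means of $\Lambda_t(q)-Y(q)$, raised to $-1$ if it is smaller. Put
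\[
\tilde E(q)=\min_{q'}\{\tilde U(q')+\dist(q,q')\},\qquad B(q)=\min\{T_{t-1}(q),\tilde E(q)+\alpha_j\}.
\]
\item Using the last sample $Y$, return
\[
X(q)=\begin{cases}
\min\{\Lambda_t(q),T_{t-1}(q)\}-Y(q)&\text{if }\Lambda_t(q)\le B(q)+3(t-1)\zeta,\\
\min\{B(q),\ \tilde U(q)+\theta^2\}&\text{otherwise.}
\end{cases}
\]
\end{enumerate}
The table $T_t(I,\cdot)$ is the mean of $R=L^{12}$ independent runs. It is computed when first needed and then stored. By induction on the level, $Y\ge0$ and $X\le T_{t-1}$ on every execution. So the tables are indeed nonincreasing.

One execution returns $W\cdot(T_S(\text{root},(0,W))+\eps)$. \textsc{RowSample} returns the minimum over $O(L)$ independent executions.

\paragraph{Arithmetic.} The actions are the paths in a layered graph of size $\tO(1)$. So Step~1 solves strongly convex programs of size $\tO(1)$ over flow polytopes. The ellipsoid method gives $\Lambda_t$ and $\mu$ to within $1/n$ in time $\tO(1)$ per state. We round them down, keeping $\mu$ nonnegative, and we use $O(L)$ bits for the margins. These errors are far below $\zeta$ and are absorbed in the bounds below.

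\subsection{Correctness analysis}

For the analysis, imagine that all tables are computed, round by round, with independent coins. For an internal node and a state, let $D_t=U_{t-1}-U_t\ge0$. Define
\[
\loss_t=\begin{cases}\min\{D_t,2\theta^2\}&\text{if }U_t-E_t-\theta^2<\alpha_j<U_{t-1}-E_t+\theta^2,\\0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:tables}
Whp, the following hold at every node of level $j\ge1$, every state, and every $t\ge1$:
\begin{enumerate}
\item[(i)] $\min\{U_t,\ E_t+\alpha_j-\theta^2\}-3t\zeta\le T_t\le E_t+3\theta$;
\item[(ii)] $T_t\ge e-j(2\delta+3S\zeta)\ge e-\eps$;
\item[(iii)] $T_t\le U_t+3\zeta+\loss_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $t$, and within a round on $j$. Expectations are conditional on the margins and on the tables of earlier rounds. We also maintain that $|T_t-\E X|\le\zeta/2$. At the leaves this is trivial, and $T_t\ge e$.

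By (ii) for the children and subadditivity, every action has value at least $e(I,q)-2\delta-(j-1)(2\delta+3S\zeta)$. By Lemma~\ref{lem:rule}(a), this lower bound also holds for $U_t$. It holds for $E_t$ because $e$ is Lipschitz. In particular, $U_t$, $\Lambda_t$ and $E_t$ lie in $[-1,2]$. Since $U_t\ge E_t$, statement (ii) will follow from (i).

\emph{Concentration.} Let $\Gamma=T_{t-1}-X$ be the decrease reported by a run. Given the first $\theta^{-5}$ samples, $\Gamma(q)$ equals $a+Y(q)$ or $a$, for a constant $a\in[0,3]$. Hence $0\le\Gamma\le3(J+1)$, and Hoeffding's inequality gives $|T_t-\E X|\le\zeta/2$ whp.

We claim that $\E\Gamma^2\le11\E\Gamma$ at every state. This is clear at leaves. By induction and Jensen's inequality, $\E Y^2\le11\E Y$. Also $\E Y\le4$, because the children's tables lie in $[-1,2]$. Therefore
\[
\E(a+Y)^2\le a(3+8)+11\E Y=11\E(a+Y),
\]
which proves the claim. In particular, $Y(q)$ has variance at most $44$.

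By~\eqref{eq:affine}, $\Lambda_t-\E Y$ is within $\zeta$ of $U_t$. Chebyshev's inequality for the groups and a Chernoff bound for the median give $|\tilde U(q)-U_t(q)|\le\theta^2$, except with probability $\exp(-\Omega(\theta^{-1/2}))=L^{-\omega(1)}$. Only the $O(\delta^{-2})$ states within distance $3$ of $q$ affect $\tilde E(q)$ or $E_t(q)$. So, with probability $1-L^{-\omega(1)}$,
\begin{equation}\label{eq:accurate}
|\tilde U(q)-U_t(q)|\le\theta^2\qquad\text{and}\qquad|\tilde E(q)-E_t(q)|\le\theta^2.
\end{equation}

Let $\bar X$ be the mean of $X(q)$ given the first $\theta^{-5}$ samples. It always lies in $[-5,2]$. A bound on $\bar X$ that holds under~\eqref{eq:accurate} therefore holds for $T_t(q)$ with an additional error of $2\zeta$. Assume~\eqref{eq:accurate} from now on.

\emph{Proof of (i).} By (i) for round $t-1$, which is trivial when $t=1$, and by $E_{t-1}\ge E_t$,
\begin{equation}\label{eq:B}
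B\ge\min\{U_{t-1},\ E_t+\alpha_j-\theta^2\}-3(t-1)\zeta .
\end{equation}
In the first case of Step~4, $\Lambda_t\le T_{t-1}+3(t-1)\zeta$, so $\bar X\ge U_t-\zeta-3(t-1)\zeta$. In the second case, $\bar X\ge\min\{B,U_t\}$. This gives the lower bound. In both cases $\bar X\le B+3S\zeta\le E_t+\theta^2+2\theta+3S\zeta$, which gives the upper bound.

\emph{Proof of (iii).} In the first case, $\bar X\le U_t+\zeta$. In the second case, $\bar X\le B<\Lambda_t\le U_{t-1}$ and $\bar X\le U_t+2\theta^2$. So $\bar X-U_t\le\min\{D_t,2\theta^2\}$.

It remains to check that this difference can be positive only when $\alpha_j$ lies in the stated interval. The second case means that $U_{t-1}\ge\Lambda_t>B+3(t-1)\zeta$. With~\eqref{eq:B}, this forces $U_{t-1}>E_t+\alpha_j-\theta^2$. A positive difference also requires $U_t<B\le E_t+\alpha_j+\theta^2$.
\end{proof}

By (ii), the output is at least $\ed(u,v)$. By (i), each table is within $3\theta$ of a $1$-Lipschitz function, and at the leaves it is exactly Lipschitz. We now bound the output from above.

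\paragraph{The loss terms.} The sequences $U_t$ and $E_t$ at level $j$ are determined by the tables at level $j-1$, which do not depend on $\alpha_j$. Fix those tables, and suppose they satisfy (ii). Then $\sum_tD_t\le3$. Over the choice of $\alpha_j$,
\[
\E\sum_t\loss_t\le\sum_t\min\{D_t,2\theta^2\}\cdot\frac{D_t+2\theta^2}{\theta}\le4\theta\sum_tD_t\le12\theta .
\]
Let $\loss(I)=\sum_t\loss_t$ at the true state $q_I$. By Markov's inequality, with probability at least $1/2$,
\begin{equation}\label{eq:loss}
\sum_{I\text{ internal}}\frac{|I|}W\loss(I)=O(J\theta).
\end{equation}

\paragraph{One node.} Let $A(I)=\sum_{t=1}^ST_t(I,q_I)$. The true states of the children form an action for $q_I$. Call $I$ narrow if this action is narrow, and \emph{wide} otherwise.

Lemma~\ref{lem:rule}(b) with $\rho=3$ gives
\[
\sum_tU_t\le\sum_tN_t+O(\theta)\qquad\text{and}\qquad\sum_tU_t\le\sum_tF_t+\theta^{-2}.
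\]
The states of one child that occur in narrow actions are within distance $4\theta$ of each other, and there are at most $\delta^{-2}$ of them. So Lemma~\ref{lem:rule}(b) applies to $N_t$ with $\rho=20\theta$ and $H(p)=O(\ell)$. If $I$ is narrow, this yields
\[
\sum_tN_t\le\avg_iA(I_i)+O(\ell\sqrt\theta).
\]
At every internal node, the definition of $F_t$ gives both $\sum_tF_t\le\avg_iA(I_i)+3$ and $\sum_tF_t\le S\,c(I,q_I)$. Combining these bounds with (iii),
\begin{equation}\label{eq:node}
A(I)\le\loss(I)+\begin{cases}
S\,c(I,q_I)+O(\theta^{-2})&\text{if }I\in\CC,\\
\avg_iA(I_i)+O(\ell\sqrt\theta)&\text{if }I\text{ is narrow},\\
\avg_iA(I_i)+O(\theta^{-2})&\text{if }I\text{ is wide}.
\end{cases}
\end{equation}
At a leaf the first line holds directly, with no loss term.

\paragraph{Few nodes are wide.} For $I=(s,t]$, let $\sigma(I)=(\pi(t)-\pi(s))/|I|\in[0,2]$, and put $V(I)=\avg_i(\sigma(I_i)-\sigma(I))^2$. Since $\sigma(I)=\avg_i\sigma(I_i)$, these variances telescope, and $\sum_I(|I|/W)V(I)\le4$.

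At the children's endpoints, $\pi$ is within $M\sqrt{V(I)}\,w_{j-1}$ of its chord over $I$. Rounding adds at most $2\delta Mw_{j-1}\le\theta w_{j-1}/2$. So a wide node has $V(I)\ge\theta^2/(4M^2)$, and
\[
\sum_{I\text{ wide}}|I|/W\le16M^2/\theta^2.
\]

Now expand~\eqref{eq:node} from the root down to $\CC$, and use~\eqref{eq:loss}. Since the tables are nonincreasing,
\[
T_S(\text{root},q_{\text{root}})\le\frac{A(\text{root})}S\le\sum_{I\in\CC}\frac{|I|}Wc(I,q_I)+O\Big(\frac{J\ell\sqrt\theta+M^2\theta^{-4}}S\Big).
\]
The last term is $O(\ell^2\eps^2+L^{-0.8+o(1)})=O(\eps)$. The state $(0,W)$ is within distance $\ed(u,v)/W+\delta$ of $q_{\text{root}}$. So one execution meets the upper bound of Theorem~\ref{thm:rows} with probability at least $1/2-o(1)$. The minimum over $O(L)$ executions meets both bounds whp.

\subsection{Runtime complexity}

A call $\textsc{Run}(I,t)$ makes $\theta^{-5}+1$ calls in the same round, one level lower. It also needs the round-$(t-1)$ tables of $I$ and of its children. These cause at most $(M+1)R$ calls in round $t-1$, and computing them produces all the earlier tables that are needed.

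A chain of calls has at most $J$ steps of the first kind and $S$ of the second. The total number of calls is therefore at most
\[
R\cdot2^{J+S+1}\,(\theta^{-5}+1)^J\,\big((M+1)R\big)^S=2^{O(J\ell^{1/3}+S\ell)}=m^{O(\ell^{-2/3})}.
\]
Which calls are made depends only on the random choices of children. Each call handles $\tO(m)$ states, in time $\tO(1)$ per state. Since $\ell^{-2/3}=o(\gamma)$ and $m^\gamma$ exceeds every power of $L$, all executions together visit at most $m^\gamma$ nodes and take time at most $m^{1+\gamma}$.\qed

\end{document}
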